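# A heat flow for the diffeomorphisms of every closed surface, and sharp smoothing of bi-Lipschitz maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andrews and Carapetis found a heat flow that preserves diffeomorphisms between flat 2-tori. We prove that between arbitrary closed Riemannian surfaces this flow exists for all time, stays in the space of diffeomorphisms, and converges exponentially to a harmonic diffeomorphism. No curvature assumption is needed. The main estimate bounds the dilatation at positive times by the initial Dirichlet energy alone. As an application, every $L$-bi-Lipschitz homeomorphism of planar domains is a limit of $(L+\varepsilon)$-bi-Lipschitz diffeomorphisms, and the corresponding statement holds on all Riemannian surfaces. The previous planar bound was $CL^{28/3}$.

## 1. Introduction

Let $u:(M,g_M)\to(N,h)$ be a diffeomorphism of surfaces. Write $\lambda_+\ge\lambda_->0$ for the singular values of $du$, $\tau(u)$ for the tension field, and $E(u)=\frac12\int|du|^2$ for the energy. Harmonic map heat flow does not preserve diffeomorphisms. In its place, Andrews and Carapetis [AC] proposed

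$$\partial_tu=\frac{\tau(u)}{(\lambda_++\lambda_-)^2}.\tag{1}$$

We write $u_t=u(\cdot,t)$. A *solution* always means a smooth solution consisting of diffeomorphisms.

### Previous results

**Flows of diffeomorphisms.** Global existence and convergence for (1) are proved in [AC] when both surfaces are flat tori. Carapetis's thesis [Ca], whose full text I have not been able to consult, obtains regularity on curved surfaces under the hypothesis of two-sided bounds on $\lambda_\pm$. Mean curvature flow deforms *area-preserving* diffeomorphisms between surfaces of the same constant curvature (Wang [W], Smoczyk [Smo]). Lee [Le] recently extended this to variable curvature by also moving both metrics by Ricci flow.

**Harmonic diffeomorphisms.** Their existence is due to Schoen–Yau [SY] and Sampson [Sa] under curvature assumptions, and to Jost–Schoen [JS] in general. For uniqueness see [CH, MM]. The homotopy types of the diffeomorphism groups were found by Smale [Sm] and Earle–Eells [EE].

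**Bi-Lipschitz approximation.** Daneri and Pratelli [DP] approximate $L$-bi-Lipschitz maps of bounded planar open sets by $CL^{28/3}$-bi-Lipschitz diffeomorphisms. This is the best bound I know of. The constant $L+\varepsilon$ was obtained for curves by Pratelli and Radici [PR].

### New results

**Theorem A.** *Let $M,N$ be closed connected Riemannian surfaces, and let $u_0:M\to N$ be a diffeomorphism with $E(u_0)\le E_0$.*

1. *Equation (1) has a unique solution starting at $u_0$, defined for all $t\ge0$.*
2. *As $t\to\infty$, $u_t$ converges in every $C^j$ to a harmonic diffeomorphism $u_\infty$. The convergence is exponential, at a rate depending only on $N$ and $E_0$.*
3. *The map $(u_0,t)\mapsto u_t$ is continuous on $\mathrm{Diff}(M,N)\times[0,\infty]$. It is therefore a strong deformation retraction onto the harmonic diffeomorphisms. It commutes with conformal maps of $M$ and isometries of $N$.*

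No flow can do this in dimensions $n\ge6$. There, the unique harmonic map homotopic to a diffeomorphism of negatively curved manifolds can fail to be injective [FOR].

The flow also forgets how degenerate the initial map was.

**Theorem B.** *Let $M,N$ be as above.*

1. *Every solution with $E(u_0)\le E_0$ satisfies*
$$\sup_M\log\frac{\lambda_+}{\lambda_-}(\cdot,t)\le C(1+t^{-3}),\qquad C=C(N,E_0).$$
2. *For every homeomorphism $f\in W^{1,2}(M,N)$ there is a solution on $(0,\infty)$ with $u_t\to f$ uniformly and in $W^{1,2}$ as $t\to0$.*

We do not claim uniqueness in part 2.

**Theorem C.** *Let $f:M\to N$ be a locally bi-Lipschitz homeomorphism between Riemannian surfaces without boundary, not necessarily compact or complete. Suppose $0<m\le\lambda_-\le\lambda_+\le L$ almost everywhere. For every $\varepsilon>0$ and every continuous $\delta:M\to(0,\infty)$ there is a $C^\infty$ diffeomorphism $F:M\to N$ with*
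$$d(F(x),f(x))<\delta(x),\qquad e^{-\varepsilon}m\le\lambda_-(F)\le\lambda_+(F)\le e^{\varepsilon}L .$$

**Corollary D.** *Let $f:\Omega\to\Omega'$ be an $L$-bi-Lipschitz homeomorphism of open subsets of $\mathbb R^2$, and let $\varepsilon>0$. There is an $(L+\varepsilon)$-bi-Lipschitz $C^\infty$ diffeomorphism $F:\Omega\to\Omega'$ with $F=f$ on $\partial\Omega$ and $\|F-f\|_\infty<\varepsilon$. If $\Omega$ is bounded and $1\le r<\infty$, one can also arrange*
$$\|DF-Df\|_{L^r}+\|D(F^{-1})-D(f^{-1})\|_{L^r}<\varepsilon.$$

No constant below $L$ is possible in general, since bi-Lipschitz bounds pass to uniform limits.

### Method and standard tools

Equation (1) is harmonic map flow for the evolving metric $g=(\lambda_++\lambda_-)^2g_M$. Because $u$ is injective, the isoperimetric constant of $g$ is controlled by the rate of energy dissipation, which is integrable in time. This allows an integral iteration that is insensitive to the sign of the curvature (§3). A Liouville theorem then turns dilatation bounds into smooth bounds (§4). Theorem C uses in addition an $L^2$ contraction property (§7).

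We use short-time existence, uniqueness and continuous dependence for quasilinear strictly parabolic systems [T]. We also use the interior $W^{2,r}$ and Schauder estimates, and the Krylov–Safonov Hölder estimate, Harnack inequality and local maximum principle [Li]. From quasiconformal theory [AIM] we need the following.

* **(Q1)** An $H$-quasiconformal homeomorphism $v$ of $\mathbb C$ satisfies
$$|v(y')-v(y)|\le C_H\max(s^H,s^{1/H})\,|v(y'')-v(y)|,\qquad s=\frac{|y'-y|}{|y''-y|}.$$
* **(Q2)** The $H$-quasiconformal homeomorphisms of $\mathbb C$ fixing $0$ and $1$ form a compact family. So do those between two fixed closed surfaces, except that on spheres a subsequence may instead converge to a constant away from one point.
* **(Q3)** The Beltrami equation with $\|\mu\|_\infty<1$ has a homeomorphic solution, unique up to conformal maps. It is a smooth diffeomorphism if $\mu$ is smooth, and interior elliptic estimates hold.

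In §§2–6 the surfaces are oriented and the maps preserve orientation. The non-orientable case follows by lifting to the orientation covers, since by uniqueness the flow commutes with the deck transformations.

## 2. Evolution equations

Put
$$g=(\lambda_++\lambda_-)^2g_M,\qquad V=\partial_tu=\tau_g(u),\qquad P=\partial_t-\Delta_g .$$
These depend only on the conformal class of $g_M$.

Let $z=x_1+ix_2$ be a conformal coordinate on $M$. In the Hermitian line bundle $u^*TN$ set
$$p=\tfrac12(\partial_1u-i\partial_2u),\qquad q=\tfrac12(\partial_1u+i\partial_2u),\qquad a=|p|,$$
and define
$$\nu=q/\bar p=pq/a^2,\qquad k=|\nu|<1 .$$
The section $\nu$ of $(u^*TN)^{\otimes2}$ does not depend on $z$. The Beltrami coefficient of $u^{-1}$ is $-\nu$.

The singular values of $du$ relative to $|dz|^2$ are $a(1\pm k)$. Hence $g=4a^2|dz|^2$ and $\Delta_g=a^{-2}\partial_z\partial_{\bar z}$. Relative to $g$, the singular values are $(1\pm k)/2$. It follows that $u:(M,g)\to N$ is 1-Lipschitz, and that
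$$|du|_g^2\ge\tfrac12,\qquad \int_M(1-k^2)\,dA_g=4|N|,\qquad |M|_g=2E(u)+2|N|.\tag{2}$$
Here $|\cdot|$ denotes area. The first variation formula gives
$$\frac{dE}{dt}=-\mathcal D,\qquad \mathcal D=\int_M|V|^2\,dA_g .\tag{3}$$

Let $K$ be the Gauss curvature of $N$, evaluated at $u$. The pullback connection satisfies
$$\nabla_{\bar z}p=\nabla_zq=a^2V,\quad \nabla_tp=\nabla_zV,\quad\nabla_tq=\nabla_{\bar z}V,\quad[\nabla_z,\nabla_{\bar z}]=\tfrac12Ka^2(1-k^2).$$
Define $\beta$ by $\nabla_{\bar z}p=\beta p$. Then $V=\beta/\bar p$, so
$$a^2\nabla_tp=(\beta_z-|\beta|^2)p.\tag{4}$$
Let $W$ be the vector field on $M$ with complex component $\beta/(2a^2)$. It is globally defined and $|W|_g=|V|$. The real part of (4) says
$$\partial_t\,dA_g=2(\operatorname{div}_gW-|W|_g^2)\,dA_g.\tag{5}$$
If $N$ is flat, then in a Euclidean coordinate on $N$ we have $\beta=(\log p)_{\bar z}$, and (4) becomes
$$P\log p=-a^{-2}|(\log p)_{\bar z}|^2 .\tag{6}$$
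The imaginary part, $P\arg p=0$, was found in [AC].

**The equation for $\nu$.** Fix a point of space-time. A holomorphic change of $z$ adds an arbitrary harmonic function to $\log a$. We may therefore choose $z$ and a unitary frame so that $p=1$ and $da=0$ at the point. There $\nabla_zp=-\bar\beta$, and the structure equations give
$$Pp=\tfrac14K(1-k^2)p,\qquad Pq=-\tfrac14K(1-k^2)q .$$
Apply $\nabla_z$ and $P$ to $q=\nu\bar p$, using $\nabla_z\bar p=\bar\beta$ and $\nabla_{\bar z}\bar p=-\beta$. This gives
$$\nabla_z\nu=\beta-\nu\bar\beta,\qquad P\nu=\bar\beta\,\nabla_{\bar z}\nu-\beta\,\nabla_z\nu-\tfrac12K(1-k^2)\nu.\tag{7}$$

**Lemma 1.** *The smooth function $\ell=1-\frac12\log(1-k^2)$ satisfies*
$$P\ell\le-|\nabla\ell|_g^2-\tfrac12Kk^2 .\tag{8}$$
*If $M$ and $N$ are flat, then $P(\pm\log\lambda_\pm)\le0$ wherever $k>0$.*

*Proof.* Where $k=0$, the function $\ell$ has a minimum with vanishing space-time differential, so (8) holds. Elsewhere, rotate $z$ and the frame so that in addition $\nu=k$ at the point.

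Put $X=\nabla_z\nu=\beta-k\bar\beta$, $Y=\nabla_{\bar z}\nu$ and $\xi=k_z=(X+\bar Y)/2$. We have
$$2kPk-2|\xi|^2=P|\nu|^2=2k\operatorname{Re}P\nu-|X|^2-|Y|^2 .$$
Substituting (7) and $\bar Y=2\xi-X$ gives
$$\begin{aligned}Pk&=2\operatorname{Re}\big(\beta(\xi-X)\big)-k^{-1}|\xi-X|^2-\tfrac12Kk(1-k^2)\\&=k|\beta|^2-k^{-1}|\beta-\xi|^2-\tfrac12Kk(1-k^2).\end{aligned}$$
With $\omega=\xi/(1-k^2)$, the chain rule yields
$$P\ell=\frac{k\,Pk}{1-k^2}-(1+k^2)|\omega|^2=-|\beta-\omega|^2-|\omega|^2-\tfrac12Kk^2 .$$
Since $|\nabla\ell|_g=k|\omega|$, this proves (8).

In the flat case, $\log\lambda_\pm$ differs from $\log a+\log(1\pm k)$ by a time-independent harmonic function. By (6), $P\log a=-|\beta|^2$ at the point. The formula for $Pk$ then gives
$$P(\pm\log\lambda_\pm)=-\frac1k\Big|\beta-\frac{\xi}{1\pm k}\Big|^2 .\qquad\square$$

**Working on the target.** We can regard any quantity as living on $N$, by composing with $u_t^{-1}$. Let $\hat g=(u_t)_*g$ and $G=\hat g^{-1}$. In the normalization above $du(e)=e+\nu\bar e$, so $G$ is a smooth function of $\nu$. Its eigenvalues relative to $h$ are $(1\pm k)^2/4$, and in particular $\operatorname{tr}G\le1$.

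For a time-dependent tensor $T$ on $N$, the term $\nabla_VT$ occurs in both $\nabla_t(T\circ u)$ and $\Delta_g(T\circ u)$, and cancels. Thus on $N$
$$P=\partial_t-G^{ij}\nabla_i\nabla_j,\tag{9}$$
where $\nabla$ is the connection of $h$. Since $k<1$, the first equation in (7) can be solved for $\beta$. So (7) is a closed system on $N$:
$$\partial_t\nu-G^{ij}(\nu)\nabla_i\nabla_j\nu=B(\nu)(\nabla\nu,\nabla\nu)-\tfrac12K(1-|\nu|^2)\nu,\qquad V=A(\nu)\nabla\nu .\tag{10}$$
Here $A$ and $B$ are universal and smooth on $\{|\nu|<1\}$.

## 3. Energy controls dilatation

In this section, lengths, areas, gradients and norms on $M$ refer to $g$. Constants depend only on $N$ and $E_0$. By (2), $|M|_g$ is bounded above and below. Put $I=1+\mathcal D$.

**Lemma 2.** *Every smoothly bounded open set $\Omega\subset M$ satisfies*
$$\min(|\Omega|,|M\setminus\Omega|)\le C\,I\cdot\operatorname{length}(\partial\Omega)^2 .$$

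*Proof.* Choose $r_0$ below the injectivity radius of $N$ so that $\chi_y=\frac12d(y,\cdot)^2$ has Hessian at least $h/2$ on $B(y,r_0)$, for every $y$. If $\partial\Omega$ has length at least $r_0$, the area bound suffices.

Otherwise let $\gamma_i$ be the components of $\partial\Omega$, with lengths $L_i$. The Jordan curve $u(\gamma_i)$ lies in a closed ball of radius $L_i/2$ about some point $y_i$. It bounds a disc in that ball. Since $u$ is a diffeomorphism, this disc is $u(U_i)$ for a disc $U_i$ with boundary $\gamma_i$. On $U_i$, (2) gives
$$\Delta_g(\chi_{y_i}\circ u)\ge\tfrac14-\tfrac12L_i|V|,\qquad|\nabla(\chi_{y_i}\circ u)|\le\tfrac12L_i .$$
Integrating over $U_i$,
$$|U_i|\le2L_i^2+2L_i\mathcal D^{1/2}|U_i|^{1/2},$$
and hence $|U_i|\le4IL_i^2$.

Modulo 2, the function $1_\Omega+\sum_i1_{U_i}$ does not jump across any $\gamma_i$, so it is almost everywhere constant. Thus, up to a null set, either $\Omega$ or its complement lies in $\bigcup U_i$. This union has area at most $4I(\sum L_i)^2$. $\square$

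By the coarea formula, Lemma 2 gives the Sobolev inequality
$$\|w-\bar w\|_2^2\le CI\|\nabla w\|_1^2,\tag{11}$$
where $\bar w$ is the mean of $w$. Apply (11) to $w^2$ and use $\|w\|_2^6\le\|w\|_1^2\|w\|_4^4$. We obtain the Nash inequality
$$\|w\|_2^4\le CI\,\|w\|_1^2\big(\|\nabla w\|_2^2+\|w\|_2^2\big).\tag{12}$$

**Proof of Theorem B(1).** We use the iteration method of Nash, Moser and Alikakos. For $m\ge2$ put $Y_m=\int\ell^m\,dA_g$. Recall that $\ell\ge1$. By (5), (8) and integration by parts,
$$Y_m'\le\int\Big[-\big(m(m-1)\ell^{m-2}+m\ell^{m-1}\big)|\nabla\ell|^2-2m\ell^{m-1}\langle\nabla\ell,W\rangle-2\ell^m|W|^2\Big]+CmY_m .$$
The two terms containing $W$ sum to at most $\frac12m^2\ell^{m-2}|\nabla\ell|^2$. Therefore
$$Y_m'\le-m\big(\tfrac m2-1\big)\int\ell^{m-2}|\nabla\ell|^2-m\int\ell^{m-1}|\nabla\ell|^2+CmY_m.\tag{13}$$

*The case $m=2$.* By (2), the set where $1-k^2\ge2|N|/|M|_g$ has area at least $2|N|$. On this set $\ell\le C$. Applying (11) to $\ell^{3/2}$, and using this set to bound the mean, we get
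$$cY_2^{3/2}\le Y_3\le C+CI\|\nabla\ell^{3/2}\|_2^2 .$$
Since $Y_2\ge4|N|$, (13) gives
$$Y_2'\le-cI^{-1}Y_2^{3/2}+CY_2 .$$

*The case $m\ge4$.* The first term of (13) is at most $-\|\nabla\ell^{m/2}\|_2^2$. So (12) gives, with constants independent of $m$,
$$Y_m'\le-cI^{-1}Y_m^2/Y_{m/2}^2+CmY_m .$$

*Iteration.* Put $Z_m=e^{-\Lambda mt}Y_m$ for a large constant $\Lambda$. Use the new time variable $\sigma(t)=\int_0^tI^{-1}$. The inequalities become
$$\frac{dZ_2}{d\sigma}\le-cZ_2^{3/2},\qquad\frac{dZ_m}{d\sigma}\le-c\frac{Z_m^2}{Z_{m/2}^2}\quad(m\ge4).$$
All the $Z_m$ are nonincreasing. The first inequality gives $Z_2(\sigma)\le C\sigma^{-2}$, whatever the initial value. With $\sigma_j=(1-2^{-j})\sigma$, the second gives
$$Z_{2^j}(\sigma_j)\le C2^j\sigma^{-1}Z_{2^{j-1}}(\sigma_{j-1})^2\qquad(j\ge2).$$
Take $2^j$-th roots, iterate, and let $j\to\infty$:
$$e^{-\Lambda t}\sup_M\ell(\cdot,t)\le C\sigma^{-1/2}Z_2(\sigma/2)^{1/2}\le C\sigma^{-3/2}.$$

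By (3) and Cauchy–Schwarz, $\sigma(t)\ge t^2/(t+E_0)$. Thus $\ell\le Ct^{-3}$ for $t\le1$. For $t>1$, apply this on $[t-1,t]$. The result follows because $\lambda_+/\lambda_-\le4/(1-k^2)$. $\square$

## 4. Dilatation controls all derivatives

**Proposition 3.** *Suppose $k\le k_0<1$ on $M\times[0,T]$, where $T\le1$. Then on $N$, with norms taken in $h$,*
$$|\nabla^j\nu|+|\nabla^{j-1}V|\le C_j(N,k_0)\,t^{-j/2}\qquad(j\ge1).$$

The proof rests on a Liouville theorem.

**Lemma 4.** *Let $u_t:\mathbb C\to\mathbb C$, $t\le0$, be a solution with Euclidean target and $k\le k_0<1$. Suppose all derivatives of $\nu$ on the target are bounded. Then each $u_t$ is affine.*

*Proof.* We work on the target, where $P=\partial_t-G^{ij}\partial_i\partial_j$ is uniformly parabolic. Write $Q_R=B_R(0)\times[-R^2,0]$. The inverse maps $v(\cdot,t)=u_t^{-1}$ are $H$-quasiconformal, with $H=(1+k_0)/(1-k_0)$. Since $Pz=0$, we have $Pv=0$.

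*Step 1: $\log p$ grows at most logarithmically.* On $\mathbb C\times(0,\infty)\times(-\infty,0]$ choose a continuous branch of
$$\zeta(y,R,t)=\log\frac{v(y+R,t)-v(y,t)}R .$$
Fix $(y,R,t)$, put $d=|v(y+R,t)-v(y,t)|$, and fix an integer $n>H/2$. We claim that for each $\epsilon>0$ and all $t\le t'\le0$,
$$|v(y',t')-v(y,t)|\le d\Big[\epsilon+C_\epsilon R^{-2n}\big(|y'-y|^2+4n(t'-t)\big)^n\Big].$$
At $t'=t$ this follows from (Q1). The right side is a supersolution, because $\operatorname{tr}G\le1$. Since $V$ is bounded, $v$ grows at most like $|y'|^H$ on bounded time intervals. So the maximum principle proves the claim. The same estimate holds with centre $y+R$ in place of $y$.

Taking $\epsilon$ small, we find $\delta=\delta(H)>0$ such that
$$|\zeta(y',R',t')-\zeta(y,R,t)|\le1$$
whenever $|y'-y|\le\delta R$, $|R'-R|\le\delta R$ and $0\le t'-t\le\delta R^2$. Indeed, the ratio of the two difference quotients stays within $1/4$ of $1$ on this connected set. Chaining this estimate gives, for $R\ge2$,
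$$|\zeta(y,R,t)-\zeta(0,R,0)|\le C\ \text{ on }Q_{2R},\qquad|\zeta(y,R,t)-\zeta(y,1,t)|\le C\log R\ \text{ everywhere}.\tag{14}$$

By (Q2), (Q3) and the bounds on $\nu$, the maps
$$e\mapsto\frac{v(y+e,t)-v(y,t)}{v(y+1,t)-v(y,t)}$$
lie in a $C^\infty_{\rm loc}$-compact family of diffeomorphisms. Hence $\zeta(y,0^+,t)-\zeta(y,1,t)$ is uniformly bounded. Moreover
$$e^{\zeta(y,0^+,t)}=\partial_1v=\frac{1-\nu}{(1-k^2)\,p},$$
and the principal logarithm of $1-\nu$ is bounded. So a continuous branch of $\log p$ satisfies $|\log p|\le C\log R$ on $Q_R$.

*Step 2: $\theta=\arg p$ is constant.* By (6), $P\theta=0$. The Krylov–Safonov estimate gives
$$\operatorname{osc}_{Q_r}\theta\le C(r/R)^\alpha\operatorname{osc}_{Q_R}\theta .$$
The right side tends to $0$ as $R\to\infty$, by Step 1.

*Step 3: $a$ is constant.* Now (6) reads $P\log a=-|\nabla\log a|_g^2$. So $w=1/a$ is a positive solution of $Pw=0$.

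The Jacobian of $v$ is comparable to $w^2$. Put $m_R=|e^{\zeta(0,R,0)}|$. By (Q1) and (14), the mean of $w(\cdot,t)^2$ over $B_{2R}$ is comparable to $m_R^2$ for every $t\in[-4R^2,0]$. The local maximum principle and the Harnack inequality give
$$\sup_{Q_R}w\le Cm_R\le C\sup_{B_{2R}}w(\cdot,-R^2)\le Cw(0,0).$$
Thus $w$ is bounded, and hence constant as in Step 2.

We have shown that $p$ is constant. Then $q_z=p_{\bar z}=0$ and $|q|<|p|$. By the classical Liouville theorem, $q$ is constant at each time. $\square$

**Proof of Proposition 3.** First, for solutions of (10) with $|\nu|\le k_0$, a bound on $\nabla\nu$ gives interior bounds on all derivatives. To see this, note that each component solves a uniformly parabolic scalar equation with bounded right side. Krylov–Safonov makes $\nu$, and so $G$, Hölder continuous. The $W^{2,r}$ estimate then makes $\nabla\nu$ Hölder continuous, and Schauder estimates do the rest. This is uniform over the rescaled metrics $R^2h$ with $R\ge1$. By parabolic scaling, it suffices to bound $t^{1/2}|\nabla\nu|$.

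Suppose that for a sequence of solutions the maxima of $t^{1/2}|\nabla\nu|$ tend to infinity. Let them be attained at $(y_i,t_i)$, and put $R_i=|\nabla\nu|(y_i,t_i)\to\infty$. Replace $h$ by $R_i^2h$ and $t$ by $R_i^2(t-t_i)$; this preserves (1). The rescaled solutions have $|\nabla\nu|(y_i,0)=1$. They also have $|\nabla\nu|\le\sqrt2$ on the intervals $[-R_i^2t_i/2,0]$, which exhaust $(-\infty,0]$.

Along a subsequence, $\nu$ and $V$ converge smoothly on compact subsets of $\mathbb C\times(-\infty,0]$, to limits with all derivatives bounded. Identify domain and target by the map at time $0$. The maps are then the flows of the fields $V$, so they converge too. The limit is a solution whose domain is the plane with the conformal structure defined by $\nu(\cdot,0)$. By (Q3), this domain is conformally $\mathbb C$. Lemma 4 now contradicts $|\nabla\nu|(0,0)=1$. $\square$

## 5. Proof of Theorem A

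### Global existence

Let $[0,T)$ be the maximal interval on which a solution exists, and suppose $T<\infty$. By Theorem B(1) and Proposition 3, the vector fields $V$ on $N$ are bounded in every $C^j$ on some interval $[t_0,T)$. We have $u_t=\Psi_t\circ u_{t_0}$, where $\Psi_t$ is their flow. Hence $u_t$ converges smoothly to a diffeomorphism as $t\to T$. Short-time existence extends the solution past $T$, a contradiction.

### Nondegeneracy of harmonic diffeomorphisms

For a section $S$ of $u^*TN$ consider the index form
$$\mathcal Q(S)=\int_M\Big(|\nabla S|_g^2-K\sum_i|S\wedge du(e_i)|^2\Big)dA_g,$$
where $e_1,e_2$ is a $g$-orthonormal frame. The next lemma is an infinitesimal form of the Reich–Strebel argument used for uniqueness in [MM].

**Lemma 5.** *If $u$ is a harmonic diffeomorphism, then every $W^{1,2}$ vector field $X$ on $M$ satisfies*
$$\mathcal Q(du\,X)\ge4\int_M(|p|-|q|)^2|X_{\bar z}|^2\,dx_1dx_2 .$$
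*Consequently $\mathcal Q\ge0$, and its kernel is $\{du\,X: X\text{ holomorphic}\}$.*

*Proof.* Put $e=|p|^2+|q|^2$. The Hopf differential $\Phi\,dz^2=p\bar q\,dz^2$ is holomorphic. For an orientation-preserving diffeomorphism $\phi$ of $M$, the chain rule and a change of variables give
$$E(u\circ\phi)-E(u)=2\int e(\phi)|\phi_{\bar z}|^2+4\operatorname{Re}\int\Phi(\phi)\,\phi_z\phi_{\bar z}.$$
Let $\phi$ be the time-$s$ flow of a smooth field $X$. The left side is $\frac12s^2\mathcal Q(du\,X)+O(s^3)$. If $\Phi\equiv0$, the inequality follows at once.

Otherwise $\Phi$ has finitely many zeros. Smooth fields vanishing near them are dense in $W^{1,2}$, so we may assume that $X$ is such a field. Use coordinates in which $\Phi=1$; their transition maps are $z\mapsto\pm z+c$. Write $\phi=z+sX+s^2Y+O(s^3)$.

The 1-forms $X\,dz$, $Y\,dz$ and $X\,d\bar X$ are globally defined. Stokes' theorem gives
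$$\int X_{\bar z}=\int Y_{\bar z}=0,\qquad\int|X_z|^2=\int|X_{\bar z}|^2 .$$
Therefore
$$\tfrac12\mathcal Q(du\,X)=2\int e|X_{\bar z}|^2+4\operatorname{Re}\int X_zX_{\bar z}\ge2\int(e-2)|X_{\bar z}|^2 .$$
Since $|p||q|=1$ in these coordinates, $e-2=(|p|-|q|)^2$. Finally, holomorphic fields do lie in the kernel, by conformal invariance of $E$. $\square$

### Exponential convergence

By Theorem B(1) and Proposition 3, the tensors $\nu(\cdot,t)$, for $t\ge1$ and all solutions with $E(u_0)\le E_0$, lie in a $C^\infty$-compact set on which $|\nu|\le k_0<1$.

Identify $u_t$ with the identity map $(N,\hat g)\to(N,h)$. Then $V$, $\mathcal D$, $\mathcal Q$ and the inner product $\int\langle\cdot,\cdot\rangle_h\,dA_{\hat g}$ are determined by $\nu$. Let $\mathcal H_\nu$ be the space of holomorphic vector fields of $(N,\hat g)$. Conformal invariance of the energy gives $V\perp\mathcal H_\nu$.

**Claim.** *There are $\delta,c>0$, depending only on $N$ and $E_0$, such that for $t\ge1$ with $\mathcal D(t)\le\delta$, we have $\mathcal Q(S)\ge c\|S\|_2^2$ for all $S\perp\mathcal H_\nu$.*

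Suppose not. Then there are $\nu_j\to\nu_\infty$ with $\mathcal D_j\to0$, and unit fields $S_j\perp\mathcal H_{\nu_j}$ with $\mathcal Q_j(S_j)\le1/j$. The identity map is harmonic for $\nu_\infty$. The $S_j$ are bounded in $W^{1,2}$. A subsequence converges weakly in $W^{1,2}$ and strongly in $L^2$ to a unit field $S$ with $\mathcal Q_\infty(S)\le0$. By Lemma 5, $S\in\mathcal H_{\nu_\infty}$.

On the other hand, $\dim\mathcal H_\nu$ depends only on the genus. By elliptic estimates, orthonormal bases of $\mathcal H_{\nu_j}$ subconverge to an orthonormal basis of $\mathcal H_{\nu_\infty}$. Hence $S\perp\mathcal H_{\nu_\infty}$. This contradiction proves the claim.

Now differentiate $\mathcal D=\int(\lambda_++\lambda_-)^{-2}|\tau(u)|^2dA_{g_M}$. The linearization of $\tau$ is the Jacobi operator, so
$$\mathcal D'=-2\mathcal Q(V)-2\int(\partial_t\log a)|V|^2\,dA_g .$$
Since $\nabla_tp=\nabla_zV$, we have $|\partial_t\log a|\le C|\nabla V|_h$. By interpolation with the uniform bounds on higher derivatives,
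$$\|V\|_{C^j(N)}\le C_j\mathcal D^{1/4}\qquad(t\ge1).\tag{15}$$
After decreasing $\delta$, we conclude that $\mathcal D'\le-c\mathcal D$ whenever $t\ge1$ and $\mathcal D\le\delta$.

By (3), $\mathcal D\le\delta$ at some time in $[1,1+E_0/\delta]$. Hence $\mathcal D\le Ce^{-ct}$ for all $t\ge1$. By (15),
$$\|V\|_{C^j(N)}\le C_je^{-ct/4},$$
with constants depending only on $j$, $N$ and $E_0$.

Write $u_t=\Psi_t\circ u_1$, where $\Psi_t$ is the flow of $V$. By Gronwall's inequality, $\Psi_t$ and its inverse converge exponentially in every $C^j$. So $u_\infty$ is a diffeomorphism, and it is harmonic because $V\to0$.

The convergence is locally uniform in $u_0$, since the constants depend on $u_0$ only through $E_0$. Together with continuous dependence on finite time intervals, this gives continuity on $\mathrm{Diff}(M,N)\times[0,\infty]$. Harmonic diffeomorphisms are stationary, and equivariance follows from uniqueness. This proves Theorem A. $\square$

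**Remark.** The classical theorems follow. Let $M$ be oriented, and let $\mathrm{Conf}_0(M)$ be the identity component of its conformal group. By Lemma 5 and the implicit function theorem, the harmonic maps near a harmonic diffeomorphism $u$ lie in a manifold of dimension $\dim\mathrm{Conf}_0(M)$. So they lie in the orbit $u\circ\mathrm{Conf}_0(M)$. By Theorem A(3), the harmonic diffeomorphisms in an isotopy class form a nonempty connected set, and hence exactly one orbit. This recovers their existence and uniqueness, and the Smale and Earle–Eells equivalence $\mathrm{Diff}_0(M)\simeq\mathrm{Conf}_0(M)$.

## 6. Proof of Theorem B(2)

By Iwaniec and Onninen [IO], a $W^{1,2}$ homeomorphism $f$ between closed oriented surfaces is a uniform and strong $W^{1,2}$ limit of diffeomorphisms $f_j$. The approximation is by local replacement in coordinate charts, and so does not depend on orientability.

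Let $u^j$ be the solution starting at $f_j$, and put $v^j_t=(u^j_t)^{-1}$. We have $|\partial_tv^j|\le|V^j|/\lambda_-$, and the Jacobian of $u^j_t$ is $\lambda_+\lambda_-$. By (3),
$$\int_Nd(v_t^j,f_j^{-1})\,dA_h\le\int_0^t\!\!\int_M\lambda_+|V^j|\,dA_{g_M}\,dt'\le\big(t\,|M|_{g_M}E(f_j)\big)^{1/2}.\tag{16}$$

By Theorem B(1) and Proposition 3, along a subsequence $\nu^j$ and $V^j$ converge smoothly on compact subsets of $N\times(0,\infty)$. Fix a small $t_0>0$. Then (16) prevents $v^j_{t_0}$ from degenerating to a constant. By (Q2) and (Q3), these maps subconverge smoothly to a diffeomorphism. Integrating $V^j$ from time $t_0$ gives a limit solution $u$ on $(0,\infty)$. It satisfies $E(u_t)\le E(f)$, and by (16), $u_t^{-1}\to f^{-1}$ in $L^1$ as $t\to0$.

The maps $u_t$ are equicontinuous for small $t$. Indeed, by the Courant–Lebesgue lemma, each point of $M$ is the centre of a small disc, of radius bounded below independently of $t$, whose boundary has short image. The image of the disc is then either a small disc or the complement of one. The second case is excluded because $u_t^{-1}$ is $L^1$-close to $f^{-1}$.

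Any uniform limit $f_*$ of $u_t$ as $t\to0$ satisfies $f_*\circ f^{-1}=\mathrm{id}$ almost everywhere. So $f_*=f$. Thus $u_t\to f$ uniformly and weakly in $W^{1,2}$. The bound $E(u_t)\le E(f)$ makes the convergence strong. $\square$

## 7. Sharp smoothing of bi-Lipschitz maps

On flat tori the flow preserves bounds on $\lambda_\pm$ [AC]. This alone does not prove Theorem C, because applying it requires smooth initial maps that already satisfy the sharp bounds. The next lemma shows that it is enough to satisfy them approximately, in an integral sense.

**Lemma 6.** *Let $M,N$ be flat tori, let $\chi\in C^\infty(N)$, and put $C_0=\sup|\nabla^2\chi|$. For either choice of sign, set*
$$\varphi=\pm\log\lambda_\pm-\chi\circ u-C_0t .$$
*Then $\int\max(\varphi,0)^2\,dA_g$ is at all times at most its initial value.*

*Proof.* Let $\psi$ solve $P\psi=0$ with smooth initial value at least $\max(\varphi(\cdot,0),0)$. Then $\psi\ge0$. By (5),
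$$\frac d{dt}\int\psi^2\,dA_g=-2\int|\nabla\psi+\psi W|_g^2\,dA_g\le0 .$$
It suffices to show $\varphi\le\psi$, since the initial value of $\psi$ can be taken uniformly close to $\max(\varphi(\cdot,0),0)$.

Suppose that for some $\epsilon>0$ the function $\varphi-\psi-\epsilon t$ has a positive maximum over $M\times[0,T]$, at $(x_0,t_0)$. By (9), $|P(\chi\circ u)|\le C_0$. If $k>0$ at this point, Lemma 1 gives a contradiction.

If $k=0$ there, use Euclidean coordinates and write
$$\pm\log\lambda_\pm=\pm\log a\pm\log(1\pm k).$$
The last term is at least $k/2$. Dropping it leaves a smooth function with a maximum at the same point. This forces $k(x,t_0)=O(|x-x_0|^2)$. Hence $\nabla\nu=0$ at the point, and so $\beta=0$ and $P\log a=0$ by (7) and (6). The smooth function then gives the same contradiction. $\square$

Write $B_r=B_r(0)\subset\mathbb C$.

**Proposition 7.** *Let $f:B_3\to\mathbb C$ be a bi-Lipschitz embedding with $\pm\log\lambda_\pm(f)\le c_\pm$ almost everywhere, where $c_\pm$ are continuous functions. For every $\varepsilon>0$ there is a bi-Lipschitz embedding $F$ with the same image such that:*

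* *$F=f$ outside $B_1$, and $F$ is smooth in $B_1$;*
* *$F$ is $C^1$ on every open set on which $f$ is $C^1$;*
* *$\pm\log\lambda_\pm(F)\le c_\pm+\varepsilon$ almost everywhere;*
* *$\|F-f\|_\infty+\|DF-Df\|_{L^1}<\varepsilon$.*

*Proof.* We may assume that $f$ preserves orientation.

*Step 1: transfer to a torus.* We use the qualitative part of [DP, Theorem 1.1]: an orientation-preserving bi-Lipschitz map of a bounded planar open set can be replaced by a bi-Lipschitz diffeomorphism with the same image and boundary values.

Apply this on $B_3\setminus\overline{B_2}$. The new map is smooth near $\partial B_{5/2}$. By the smooth Schoenflies theorem and isotopy extension, its restriction to $B_{5/2}$ extends to a bi-Lipschitz homeomorphism of $\mathbb C$ that is the identity outside a compact set. This defines a bi-Lipschitz self-map of a large square torus $\mathbb T$, equal to the original map on $B_2$. We call it $f$ again, and identify maps of $\mathbb T$ with their lifts.

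Choose $\chi_\pm\in C^\infty(\mathbb T)$ with
$$\pm\log\lambda_\pm(f)\le\chi_\pm\circ f\ \text{ a.e. on }\mathbb T,\qquad\chi_\pm\circ f\le c_\pm+\varepsilon/2\ \text{ on }B_1 .$$
Constants below may depend on $f$ and $\chi_\pm$.

*Step 2: flow from $f$.* There are smooth, uniformly quasiconformal diffeomorphisms $f_j$ of $\mathbb T$ converging to $f$ in $W^{1,r}$ for some $r>2$.

To construct them, mollify the Beltrami coefficient $\mu$ of $f$ to get $\mu_j$. Normalize the solutions of the corresponding Beltrami equations as $\phi_j=z+b_j\bar z+\text{periodic}$, with $\phi_j(0)=f(0)$. Then
$$\partial_{\bar z}\phi_j=(1-\mu_j\mathcal S)^{-1}\mu_j,$$
where $\mathcal S$ is the periodic Beurling transform. Choose $r>2$ with $\|\mu\|_\infty\|\mathcal S\|_{L^r\to L^r}<1$. The Neumann series shows that $\phi_j\to f$ in $W^{1,r}_{\rm loc}$ and $b_j\to0$. Let $f_j$ be $\phi_j$ followed by the inverse of $z\mapsto z+b_j\bar z$.

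Along a subsequence $Df_j\to Df$ almost everywhere. Consequently
$$\int_{\mathbb T}\max\big(\pm\log\lambda_\pm(f_j)-\chi_\pm\circ f_j,\,0\big)^2\,\big(\lambda_+(f_j)+\lambda_-(f_j)\big)^2\,dx\to0.\tag{17}$$
Here we used that the integrands are at most $C(1+|Df_j|^r)$, by uniform quasiconformality.

Let $u^j$ be the solution starting at $f_j$. By (8), its maximal dilatation is nonincreasing. So Proposition 3 applies uniformly in $j$ on $[0,1]$. As in §6, a subsequence converges smoothly for $0<t\le1$ to a solution $u$, and
$$|\partial_tu|\le Ct^{-1/2},\qquad|u_t-f|\le Ct^{1/2}.\tag{18}$$
Lemma 6 and (17) give the sharp bounds
$$\pm\log\lambda_\pm(u_t)\le\chi_\pm\circ u_t+Ct .\tag{19}$$
In particular the maps $u_t$ are uniformly bi-Lipschitz. Apply elliptic estimates to the Beltrami equation of $u_t^{-1}$ on balls of radius $\sqrt t$. With Proposition 3 this gives
$$|D^2u_t|\le Ct^{-1/2}.\tag{20}$$

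*Step 3: convergence of derivatives.* We claim that $Du_t(x)\to Df(x)$ wherever $f$ is differentiable, and locally uniformly on open sets where $f$ is $C^1$.

Let $A_x$ be the first-order Taylor polynomial of $f$ at $x$. For $0<\epsilon<1$ and all $x'$,
$$|f(x')-A_x(x')|\le\epsilon|x'-x|+C_\epsilon|x'-x|^2 .$$
The constant $C_\epsilon$ is locally uniform in $x$ where $f$ is $C^1$.

The map $u-A_x$ solves $Pw=0$, and the diffusion coefficient $(\lambda_++\lambda_-)^{-2}$ is bounded. So $\rho=|x'-x|^2+Ct$ is a supersolution for large $C$, and hence so is $\epsilon\sqrt\rho+C_\epsilon\rho$. By the maximum principle,
$$|u_t-A_x|\le C(\epsilon\sqrt t+C_\epsilon t)\quad\text{on }B(x,\sqrt t).$$
Take difference quotients of step $\sqrt{\epsilon t}$ and use (20). This yields
$$|Du_t(x)-Df(x)|\le C\big(\sqrt\epsilon+C_\epsilon\sqrt{t/\epsilon}\big),$$
which proves the claim.

*Step 4: stop the flow at a variable time.* Fix a smooth $\eta:\mathbb T\to[0,1]$ with $\{\eta>0\}=B_1$. Put $u_0=f$. For small $s>0$ define
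$$t(x)=s^2\eta(x)^4,\qquad F(x)=u(x,t(x)).$$
Then $F$ is smooth in $B_1$ and equals $f$ outside $B_1$. By (18),
$$|u(x',t(x))-u(x',t(x'))|\le C\big|\sqrt{t(x)}-\sqrt{t(x')}\big|\le Cs|x-x'| .$$
The maps $u_t$ are uniformly bi-Lipschitz, so for small $s$ the lift of $F$ is a bi-Lipschitz homeomorphism of $\mathbb C$. It follows that $F(B_1)=f(B_1)$.

On $B_1$, (18) also gives
$$|F-f|\le Cs\eta^2,\qquad|DF(x)-Du_{t(x)}(x)|\le|\partial_tu|\,|\nabla t|\le Cs\eta(x).\tag{21}$$
With (19), this gives $\pm\log\lambda_\pm(F)\le\chi_\pm\circ f+Cs$ on $B_1$. This is at most $c_\pm+\varepsilon$ for small $s$. By Step 3 and dominated convergence, $DF\to Df$ in $L^1$ as $s\to0$.

Finally, suppose $f$ is $C^1$ near $x_0\in\partial B_1$. The first bound in (21) shows that $F$ is differentiable at the nearby points of $\partial B_1$, with derivative $Df$. The second bound and Step 3 show that $DF$ is continuous there.

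Use this $F$ on $B_2$ and the original map on $B_3\setminus B_2$. $\square$

**Proof of Theorem C.** Choose a countable, locally finite family of relatively compact isothermal discs $B_3^i\subset M$ such that the smaller discs $B_1^i$ cover $M$. Arrange that each $f(\overline{B_3^i})$ lies in an isothermal chart of $N$. Decrease $\delta$ so that every continuous map $\delta$-close to $f$ is proper and sends each $\overline{B_3^i}$ into the same chart.

In these charts, the logarithms of the Riemannian and Euclidean singular values differ by a continuous function of the point and its image. We can therefore apply Proposition 7 successively in $B_3^1,B_3^2,\dots$. Choose the errors so that step $i$ loses at most $2^{-i-1}\varepsilon$ in the bounds for $\log\lambda_\pm$ and moves images by less than $2^{-i-1}\delta$.

After step $i$, the map is a locally bi-Lipschitz homeomorphism that is $C^1$ on $B_1^1\cup\dots\cup B_1^i$. The sequence is eventually constant on each compact set. Its limit is an injective $C^1$ map satisfying the required bounds with $\varepsilon/2$ and $\delta/2$. It is a proper local diffeomorphism whose image meets every component of $N$, so it is onto.

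A sufficiently close smooth approximation in the strong $C^1$ topology is again a diffeomorphism [H, Chapter 2]. It satisfies the stated bounds. $\square$

**Proof of Corollary D.** Put $L'=L+\varepsilon/2$. Theorem C gives $F$ with singular values in $[1/L',L']$. If $\Omega=\mathbb R^2$, then $F$ is $L'$-bi-Lipschitz.

Otherwise put $d(x)=\operatorname{dist}(x,\partial\Omega)$, and require $|F-f|<\gamma\min(1,d)$ for a small $\gamma>0$. Then $F=f$ on $\partial\Omega$. Take $x,x'\in\Omega$ with $d(x)\ge d(x')$.

* If $|x-x'|\ge d(x)/(4LL')$, then $F(x)-F(x')$ differs from $f(x)-f(x')$ by at most $8LL'\gamma|x-x'|$.
* Otherwise the segment $[x,x']$ lies in $\Omega$, so $|F(x)-F(x')|\le L'|x-x'|<d(x)/(4L)$. Since $\operatorname{dist}(f(x),\partial\Omega')\ge d(x)/L$, the segment $[F(x),F(x')]$ lies in $\Omega'$. Hence $|x-x'|\le L'|F(x)-F(x')|$.

So $F$ is $(L+\varepsilon)$-bi-Lipschitz for small $\gamma$.

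In the planar case we may use affine charts in the proof of Theorem C, and make the sum of the $L^1$ errors in the derivative arbitrarily small. Since the derivatives are bounded, we obtain a sequence $F_n$ with $DF_n\to Df$ in every $L^r$, $r<\infty$.

For bounded $\Omega$, the same holds for the inverses. Indeed $D(F_n^{-1})=(DF_n)^{-1}\circ F_n^{-1}$, and the maps $F_n^{-1}$ are uniformly bi-Lipschitz and converge uniformly to $f^{-1}$. The convergence follows by a change of variables, after approximating $(Df)^{-1}$ in $L^r$ by continuous functions. $\square$

## References

[AC] B. Andrews, A. Carapetis, *A heat flow for diffeomorphisms of flat tori*, arXiv:1609.08317.

[AIM] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton, 2009.

[Ca] A. Carapetis, *Geometric flows of diffeomorphisms*, PhD thesis, Australian National University.

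[CH] J.-M. Coron, F. Hélein, *Harmonic diffeomorphisms, minimizing harmonic maps and rotational symmetry*, Compositio Math. 69 (1989).

[DP] S. Daneri, A. Pratelli, *Smooth approximation of bi-Lipschitz orientation-preserving homeomorphisms*, Ann. Inst. H. Poincaré Anal. Non Linéaire 31 (2014), 567–589.

[EE] C. Earle, J. Eells, *A fibre bundle description of Teichmüller theory*, J. Differential Geom. 3 (1969).

[FOR] F. T. Farrell, P. Ontaneda, M. S. Raghunathan, *Non-univalent harmonic maps homotopic to diffeomorphisms*, J. Differential Geom. 54 (2000).

[H] M. Hirsch, *Differential Topology*, Springer, 1976.

[IO] T. Iwaniec, J. Onninen, *Monotone Sobolev mappings of planar domains and surfaces*, arXiv:1505.06439.

[JS] J. Jost, R. Schoen, *On the existence of harmonic diffeomorphisms between surfaces*, Invent. Math. 66 (1982).

[Le] P.-H. Lee, *Deforming area-preserving maps between surfaces by mean curvature flow coupled with Ricci flow*, arXiv:2609.19724.

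[Li] G. Lieberman, *Second Order Parabolic Differential Equations*, World Scientific, 1996.

[MM] V. Marković, M. Mateljević, *A new version of the main inequality and the uniqueness of harmonic maps*, J. Anal. Math. 79 (1999).

[PR] A. Pratelli, E. Radici, *On the piecewise approximation of bi-Lipschitz curves*, arXiv:1505.06510.

[Sa] J. H. Sampson, *Some properties and applications of harmonic mappings*, Ann. Sci. École Norm. Sup. 11 (1978).

[SY] R. Schoen, S.-T. Yau, *On univalent harmonic maps between surfaces*, Invent. Math. 44 (1978).

[Sm] S. Smale, *Diffeomorphisms of the 2-sphere*, Proc. Amer. Math. Soc. 10 (1959), 621–626.

[Smo] K. Smoczyk, *Angle theorems for the Lagrangian mean curvature flow*, Math. Z. 240 (2002).

[T] M. Taylor, *Partial Differential Equations III*, Springer, Chapter 15.

[W] M.-T. Wang, *Deforming area preserving diffeomorphism of surfaces by mean curvature flow*, Math. Res. Lett. 8 (2001), 651–662.
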